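\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\numberwithin{equation}{section}
\def\R{\mathbf{R}}\def\C{\mathbf{C}}\def\E{\mathbb{E}}
\def\H{\mathcal{H}}\def\B{\mathcal{B}}\def\N{\mathcal{N}}
\def\O{\mathcal{O}}\def\W{\mathcal{W}}\def\En{\mathcal{E}}
\def\f{\mathbf{f}}\def\z{\mathfrak{z}}\def\cc{\mathfrak{c}}\def\h{\mathfrak{h}}
\def\vp{\varphi}\def\e{\epsilon}\def\g{\gamma}\def\al{\alpha}
\def\la{\langle}\def\ra{\rangle}\def\Sym{\mathrm{Sym}}

\title{The Bogomolny--Schmit Law for Hecke Eigenfunctions on the Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that all but $O(l^{49/50})$ of the Hecke eigenfunctions of degree $l$ on the sphere have $(c_{NS}+o(1))l^2$ nodal domains, where $c_{NS}$ is the Nazarov--Sodin constant of random spherical harmonics. These eigenfunctions converge locally to Berry's random wave, and a positive proportion of their nodal domains lie in discs of radius $3/l$. Under the generalized Lindel\"of hypothesis there are no exceptions.
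\end{abstract}

\maketitle

\section{Introduction}

Let $\H_l$ be the space of spherical harmonics of degree $l$ on $S^2$, with norms taken for the uniform probability measure. For real $\vp\in\H_l$ let $\N(\vp)$ be the number of nodal domains, that is, of components of $\{\vp\ne0\}$. Courant's theorem gives $\N(\vp)\le(l+1)^2$, while the examples of Stern and Lewy have at most three nodal domains in arbitrarily large degree.

Let $\O$ be the Hurwitz order in the Hamilton quaternions, acting on $S^2$ by conjugation, and $\O(n)$ its set of elements of norm $n$. We normalize the Hecke operators as
\[
T_n\vp(x)=\frac1{24\sqrt n}\sum_{\g\in\O(n)}\vp(\g.x).
\]
They annihilate the orthogonal complement of $\H_l^{\O^\times}$. This space has a real orthonormal basis $\B_l$ of \emph{Hecke eigenfunctions}, $T_n\vp=\lambda_\vp(n)\vp$, and $|\B_l|=l/6+O(1)$. By Eichler \cite{Ei}, for $l\ge1$ the series $f_\vp=\sum\lambda_\vp(n)n^{l+1/2}e^{2\pi inz}$ are distinct newforms of level $2$ and weight $2l+2$. In particular Deligne's bound $|\lambda_\vp(n)|\le d(n)$ holds.

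Hecke eigenfunctions are expected to behave like random waves \cite{Be,BSS,Mag}. Following \cite{ABL,In}, choose a Haar random $g\in\mathrm{SO}(3)$ and form the random function
\[
F_\vp(v)=\vp\big(g\exp_{o}(v/l)\big),\qquad v\in\R^2,
\]
where $o$ is the north pole. A sequence with $l\to\infty$ \emph{converges to Berry's wave} if $F_\vp$ converges in law, in $C^\infty(\R^2)$, to the centered Gaussian field with covariance $J_0(|v-v'|)$. Bogomolny and Schmit \cite{BS} predicted that the nodal count of both random and chaotic waves is asymptotic to a universal multiple of the eigenvalue. Nazarov and Sodin \cite{NS} proved this for random spherical harmonics: $\N/l^2$ concentrates at a constant $c_{NS}>0$.

Magee \cite{Mag} conjectured the same mean value for Hecke eigenfunctions, and proved the following.

\begin{thm}[Magee]
For even $l$ the mean of $\N(\vp)$ over $\B_l$ is $\gg_\e l^{1/4-\e}$. Under the generalized Lindel\"of hypothesis, $\N(\vp)\gg_\e l^{1/12-\e}$ for every $\vp\in\B_l$.
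\end{thm}

His proof counts sign changes on a geodesic fixed by a reflection, as do Ghosh, Reznikov and Sarnak \cite{GRS} and Jang and Jung \cite{JJ} for Maass forms; see also \cite{Ze}. This method can detect only $O(l)$ domains. Magee therefore asked whether some sequence of Hecke eigenfunctions has even one nodal domain in a disc of radius $O(1/l)$. The full order of growth was obtained by Bourgain \cite{Bo} for certain eigenfunctions on the flat torus, using their explicit Fourier series.

We now state our main results.

\begin{thm}[The Bogomolny--Schmit law for almost all eigenfunctions]\label{main}
There are sets $\B_l'\subset\B_l$ with $|\B_l\setminus\B'_l|\ll l^{49/50}$ such that, for any sequence $\vp\in\B_l'$ with $l\to\infty$,
\begin{enumerate}
\item $\N(\vp)=(c_{NS}+o(1))\,l^2$;
\item $\gg l^2$ nodal domains of $\vp$ are contained in discs of radius $3/l$;
\item $\vp$ converges to Berry's wave.
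\end{enumerate}
\end{thm}

\begin{coro}[The mean number of nodal domains]\label{mean}
As $l\to\infty$,
\[
\frac1{|\B_l|}\sum_{\vp\in\B_l}\N(\vp)=(c_{NS}+o(1))\,l^2 .
\]
\end{coro}

\begin{thm}[No exceptions, assuming Lindel\"of]\label{uniform}
Assume the Lindel\"of hypothesis for triple product $L$-functions of newforms of level $2$. Then Theorem \ref{main} holds with $\B'_l=\B_l$.
\end{thm}

There is no restriction on the parity of $l$. The $o(1)$ terms are ineffective, and we do not reach the variance predicted in \cite{BS}.

Let us sketch the proofs. Arithmetic is used only in Section \ref{arith}, to show that most Hecke eigenfunctions spread their energy evenly over the great circles. We combine the theta function method of Khayutin and Steiner \cite{KS} with Hecke averaging in the spirit of \cite{BLL} and the amplifier of \cite{IS}. It follows in Section \ref{local} that almost every ergodic component of a local limit has covariance $J_0$. The next statement then identifies the limit.

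\begin{thm}\label{gauss}
Let $\R^2$ act ergodically on a probability space. A real function in $L^4$ whose spectral measure has a bounded density with respect to arc length on the unit circle is a Gaussian random variable.
\end{thm}

Foia\c s and Str\u atil\u a \cite{FS} proved a theorem of this kind for spectra in Kronecker sets; see also \cite{Pa}. Curvature alone is not enough here, since the limits of theta sums \cite{Mar} have spectrum on a parabola and are not Gaussian.

If Theorem \ref{gauss} fails, we take a counterexample as far from Gaussian as possible. Its self-joinings near the diagonal form a Lie group (Section \ref{rigid}). As in Ratner's work on horocycle flows \cite{Ra}, nearby orbits can then separate only by drifting along this group. In Section \ref{deriv}, whose scheme recalls the Coleman--Mandula theorem \cite{CM}, we enlarge $\R^2$ to a group for which every drift is linear and acts on a certain plane by rotation. This is where the equation of the circle is used. Sections \ref{uc} and \ref{count} deduce that the counterexample shows only about $R$ different patterns on discs of radius $R$, whereas its fourth moments require $\gg R^2$.

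\section{Arithmetic estimates}\label{arith}

For $\omega\in S^2$ let $v_\omega\in\H_l$ be a unit highest weight vector for rotations about $\omega$. Then $|\la v_\omega,v_{\omega'}\ra|=\cos^{2l}(d(\omega,\omega')/2)$. For a real unit vector $\vp\in\H_l$ put
\[
U_\vp(\omega)=(2l+1)|\la v_\omega,\vp\ra|^2,\qquad
\En(\vp)=\sum_{j\ge1}\frac{\|P_jU_\vp\|^2}{j},
\]
where $P_j$ is the projection to degree $j$. The function $U_\vp$ is an even probability density.

\begin{lemma}\label{theta}
Uniformly in $\omega$, $\sum_{\vp\in\B_l}U_\vp(\omega)^2\ll_\e l^{1+\e}$.
\end{lemma}

\begin{proof}
Put $k=2l+2$, $x_\vp=|\la v_\omega,\vp\ra|^2$ and $c(n)=\la T_nv_\omega,v_\omega\ra=\sum x_\vp\lambda_\vp(n)$. Let $\Theta_\pm$ be the sum of $x_\vp f_\vp$ over the $\vp$ with $\lambda_\vp(2)=\pm2^{-1/2}$. Its normalized coefficients are $(c(n)\pm\sqrt2c(2n))/2$. The function $y^k|\Theta_\pm|^2$ is invariant under the group generated by $\Gamma_0(2)$ and the Fricke involution, which has a fundamental domain in $\{|x|\le\frac12,\ y\ge\frac12\}$. The $f_\vp$ are orthogonal, and $\la f_\vp,f_\vp\ra\gg(4\pi)^{-k}\Gamma(k)k^{-\e}$ by \cite{HL}. Parseval's identity therefore gives
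\[
\sum_\vp x_\vp^2\ll l^{\e}\sum_n\big(|c(n)|^2+|c(2n)|^2\big)\frac{\Gamma(k-1,2\pi n)}{\Gamma(k)}
\ll l^{\e-1}\Big(1+\sum_{n\le2l}|c(n)|^2\Big).
\]
If $\g=t+u\in\O(n)$, with $t$ real and $u$ imaginary, then $|\la\g v_\omega,v_\omega\ra|=(1-|u\times\omega|^2/n)^l$. For $n\le2l$ this is negligible unless $|u\times\omega|\le l^\e$. Let $M(n)$ count these $\g$. It suffices to show that $\sum_{n\le N}M(n)^2\ll Nl^{O(\e)}$ for $N\le 2l$.

This sum counts solutions of $t^2+|u|^2=t'^2+|u'|^2\le N$. There are $\ll N^{1/2}l^{2\e}$ choices for each of $u,u'$. If $|u|\ne|u'|$, the divisor bound leaves $O(l^\e)$ choices of $(t,t')$. If $|u|=|u'|$, then $t'=\pm t$, and each $u$ allows $l^{O(\e)}$ values of $u'$. Both cases contribute $\ll Nl^{O(\e)}$.
\end{proof}

\begin{lemma}\label{amp}
For $j\ge1$, $\sum_{\vp\in\B_l}\|P_jU_\vp\|^2\ll j^2l^{1-1/14}$.
\end{lemma}

\begin{proof}
Let $\psi\in\H_j$ be a real unit vector, so that $\|\psi\|_\infty^2\le2j+1$. Define
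\[
S=(2l+1)\int\psi(\omega)\la\,\cdot\,,v_\omega\ra v_\omega\,d\omega .
\]
Then $\la S\vp,\vp\ra=\int\psi U_\vp$ and $\|S\|_{HS}^2\ll jl$. Let $n,m$ run over the odd primes $p\le N$ and their squares. Since $\lambda_\vp(p)^2+\lambda_\vp(p^2)^2\ge3/4$,
\[
\frac{N^2}{\log^2N}\sum_\vp\la S\vp,\vp\ra^2\ll\Big\|\sum_nT_nST_n\Big\|_{HS}^2
=\sum_{n,m}\mathrm{tr}(T_nT_mST_nT_mS).
\]
The $O(N)$ pairs that are not coprime contribute $O(jlN)$. For a coprime pair put $r=nm\le N^4$. Its term is $(24^2r)^{-1}\sum_{\g,\g'\in\O(r)}\mathrm{tr}(\g S\g'S)$.

The terms $\g'=\pm\bar\g$ contribute $O(jlr^{-1/2})$, by Deligne's bound on $\H_j$ and the equivariance of $\psi\mapsto S$. In every other term $\g'\g$ is a rotation by an angle $\gg1/r$, and
\[
|\mathrm{tr}(\g S\g'S)|\ll jl^2\iint|\la\g v_\omega,v_{\omega'}\ra\la\g'v_{\omega'},v_\omega\ra|
\ll jl\int e^{-cl\,d(\g'\g\omega,\omega)^2}d\omega\ll jr^2 .
\]
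The total is $O(j(lN+N^{14}))$. Take $N=l^{1/13}$ and sum over an orthonormal basis of $\H_j$.
\end{proof}

We use Lemma \ref{amp} for $j\le l^{1/42}$ and Lemma \ref{theta} for larger $j$. This gives
\begin{equation}\label{avg}
\frac1{|\B_l|}\sum_{\vp\in\B_l}\En(\vp)\ll_\e l^{-1/42+\e}.
\end{equation}

For the conditional estimate we need some standard formulas on angular momentum \cite{Ed}. Let $\Pi_j$ be the projection of $\H_l\otimes\H_l$ to its component of degree $j\le2l$. Put $p(j)=\|\Pi_j(\vp\otimes\vp)\|^2$, which vanishes for odd $j$. For $v\in\H_l$ let $\vp_v(g)=\sqrt{2l+1}\la gv,\vp\ra$. Schur orthogonality on $\mathrm{SO}(3)$ gives
\begin{equation}\label{schur}
\|P_j(\vp_v\vp_{v'})\|^2=\frac{(2l+1)^2}{2j+1}\|\Pi_j(v\otimes v')\|^2\,p(j).
\end{equation}
Taking zonal vectors, and then extreme weight vectors, we obtain for even $j$
\begin{align}
\|P_j(\vp^2)\|^2&=w_jp(j),\quad
w_j=(2l+1)^2\begin{pmatrix}l&l&j\\0&0&0\end{pmatrix}^2\asymp\frac{l^{3/2}}{(j+1)\sqrt{2l-j+1}},\label{wj}\\
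\|P_jU_\vp\|^2&=\frac{(2l+1)^2(2l)!^2}{(2l-j)!(2l+j+1)!}\,p(j).\label{uj}
\end{align}
The factor in \eqref{uj} is $\ll le^{-j^2/4l}$, and it is $\asymp l$ for $j\le\sqrt l$.

\begin{lemma}\label{GLH}
Under the hypothesis of Theorem \ref{uniform}, $\En(\vp)\ll_\e l^{-1/2+\e}$ for all $\vp\in\B_l$.
\end{lemma}

\begin{proof}
Ichino's formula \cite{Ic}, discussed for the sphere in \cite{SG}, gives for $\psi\in\B_j$, $j\ge1$,
\[
\la\vp^2,\psi\ra^2\ll\begin{pmatrix}l&l&j\\0&0&0\end{pmatrix}^2
\frac{L(\frac12,f_\vp\times f_\vp\times f_\psi)}{L(1,\mathrm{Ad}f_\vp)^2L(1,\mathrm{Ad}f_\psi)}.
\]
The first factor is the archimedean integral of matrix coefficients. The integral at $2$ is over a compact group and is bounded. By Lindel\"of and \cite{HL} the quotient is $O(l^\e)$. Summing over $\psi$ gives $p(j)\ll jl^{-2+\e}$, and \eqref{uj} finishes the proof.
\end{proof}

\section{Local limits}\label{local}

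\begin{lemma}\label{low}
For real unit $\vp\in\H_l$ and $0<\eta\le2$,
\[
\sum_{0<j\le\eta l}\|P_j(\vp^2)\|^2\ll\eta+\En(\vp).
\]
\end{lemma}

\begin{proof}
The terms $j\le\sqrt l$ contribute $O(\En(\vp))$ by \eqref{wj} and \eqref{uj}. Let $j>\sqrt l$.

A unit vector $\Psi\in\H_l\otimes\H_l$ defines a probability density $(2l+1)^2|\la\Psi,v_\omega\otimes v_{\omega'}\ra|^2$ on $S^2\times S^2$. The operator $S$ attached above to the coordinate $\omega_i$ is the $i$th angular momentum divided by $l+1$. So if $\Psi$ has degree $j$, the Casimir identity gives
\[
\E|\omega+\omega'|^2=4-\E|\omega-\omega'|^2=\frac{j(j+1)+2l+2}{(l+1)^2}.
\]
If $1/w_j\in[r,2r]$, one of the two expectations is $O(r^2)$. Hence the event $\min|\omega\pm\omega'|\le Cr$ has probability at least $1/2$. The probability of this rotation invariant event is a quadratic form in $\Psi$ which is diagonal in $j$. Taking $\Psi=\vp\otimes\vp$ and majorizing by the heat kernel, we get
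\[
\sum_{\substack{j>\sqrt l\\ 1/w_j\in[r,2r]}}p(j)\ll\iint_{|\omega-\omega'|\le Cr}U_\vp(\omega)U_\vp(\omega')
\ll r^2\sum_{i\ge0}e^{-r^2i^2}\|P_iU_\vp\|^2 .
\]
Divide by $r$ and sum over dyadic $r\ll\eta$.
\end{proof}

\begin{prop}\label{cov}
Suppose that $l\to\infty$ and $\En(\vp)\to0$. Then the fields $F_\vp$ are tight, every limit $F$ is stationary with $\E F(0)^4<\infty$, and almost every ergodic component of $F$ has the uniform probability measure on the unit circle as its spectral measure.
\end{prop}

\begin{proof}
All derivatives of $F_\vp$ are locally bounded in mean square, which gives tightness. A limit solves $(\partial_1^2+\partial_2^2+1)F=0$, and it is stationary by invariance of Haar measure. Lemma \ref{low} with $\eta=2$ bounds its fourth moment.

Let $v_k$ be the standard weight vectors about $o$. Fix $k\ge0$ and put $q=\vp_{v_k}\vp_{v_0}$. Up to a constant of modulus one, $q$ converges jointly with $F_\vp$ to $F\cdot(\partial_1+i\partial_2)^kF$ at the origin. For even $j$, the Clebsch--Gordan coefficients $x_m=\la l\,m;j\,{-m}\,|\,l\,0\ra$ satisfy $x_{-1}=x_1$ and the Casimir recurrence
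\[
(2m^2-j(j+1))x_m=b_mx_{m+1}+b_{m-1}x_{m-1},
\]
where $b_m^2=(l-m)(l+m+1)(j-m)(j+m+1)$. For $m<\min(j,k)$ we have $b_m\asymp_klj$, and $x_k=0$ if $k>j$. So $|x_k|\ll_k|x_0|$. By \eqref{schur} and the symmetry of the $3j$-symbol, this says that $\|P_jq\|\ll_k\|P_j(\vp^2)\|$.

Apply to $q$ the heat operator of $\mathrm{SO}(3)$ at time $R^2/l^2$. By Lemma \ref{low}, the result differs from the constant $\delta_{k0}$ by $O_k(R^{-1}+\En(\vp))$ in mean square. In the limit this operator becomes a Gaussian average over translations of size $R$. Let $R\to\infty$ and use the ergodic theorem. We find that the $k$th Fourier coefficient of the spectral measure of almost every component is $\delta_{k0}$.
\end{proof}

\section{A rigid system}\label{rigid}

The next four sections prove Theorem \ref{gauss}. A \emph{system} is an ergodic measure preserving action of $\R^2$ on a standard probability space. A \emph{wave} is a function in $L^4$ whose spectral measure is absolutely continuous with respect to arc length on the unit circle. We write $\W$ for the space of real waves. If a wave has spectral density at most $\beta$, then by Plancherel its covariance $c$ satisfies, on every disc of radius $R\ge1$,
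\begin{equation}\label{decay}
\int|c(v)|^2dv\ll_\beta R .
\end{equation}

\begin{lemma}\label{wick}
The joint cumulant of any four waves in a system vanishes. In particular $\|h\|_4^4=3\|h\|^4$ on $\W$, and $\W$ is closed in $L^2$.
\end{lemma}

\begin{proof}
Let $\kappa(v_1,\dots,v_4)$ be the cumulant of the four waves translated by $v_1,\dots,v_4$. It is a bounded function. Four unit vectors with sum zero form two opposite pairs, so $\hat\kappa$ is supported on the three sets
\[
N_j=\Big\{|\xi_i|=1,\ \sum\xi_i=0,\ \xi_1+\xi_j=0\Big\},\qquad j=2,3,4 .
\]
Suppose that a convolution of $\kappa$ with a Schwartz function has spectrum in a single $N_j$. Then it is invariant under simultaneous translation of $v_1$ and $v_j$. Its mean under these translations is zero, by ergodicity and the decay of covariances, so it vanishes. Hence $\hat\kappa$ is supported on the pairwise intersections of the $N_j$. These are three disjoint compact sets, and the same argument removes each of them.
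\end{proof}

\begin{prop}\label{lie}
Suppose that Theorem \ref{gauss} is false. Then there is a system $X$, generated by the translates of a finite tuple $\f=(f,k_1,\dots,k_r)$ of real waves, in which $f\ne0$ has bounded spectral density and the following hold. Let $Z$ be the group of automorphisms of $X$ commuting with $\R^2$, viewed as unitary operators.
\begin{enumerate}
\item For some $\e_0>0$, every ergodic self-joining with $\|\f(x)-\f(x')\|\le\e_0$ is the graph of an element of $Z$.
\item $Z$ is a Lie group, and $z\mapsto z\f$ is a $C^1$ embedding.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{A maximizer.} For suitable $t$ and $\beta$, the functional
\[
u(f)=\E\cos(f+t)-e^{-\|f\|^2/2}\cos t
\]
has supremum $m>0$ over all real waves of spectral density at most $\beta$ in all systems. Within one system these waves form a convex set. The stationary fields of a maximizing sequence are tight and bounded in $L^4$, so we may pass to a limit field. By Lemma \ref{wick} and \eqref{decay}, their empirical covariances over discs of radius $R$ have variance $O(1/R)$. This persists in the limit. So almost all ergodic components of the limit have the same covariance, and one of them provides a wave $f$ with $u(f)=m$.

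\emph{The second variation.} In any system containing $f$, define an operator on $\W$ by
\[
\la M_fh,k\ra=\E\big[\cos(f+t)(hk-\E hk)\big].
\]
For orthonormal waves $h_i$, the functions $h_ih_j-\delta_{ij}$ with $i\le j$ are orthogonal by Lemma \ref{wick}. Bessel's inequality gives $\|M_f\|_{HS}\le2$ and $\|M_f-M_g\|_{HS}\le2\|f-g\|$. The second derivative of $u$ at $g$ in the direction $h$ is
\begin{equation}\label{hess}
-u(g)\|h\|^2-\la M_gh,h\ra-e^{-\|g\|^2/2}\la g,h\ra^2\cos t .
\end{equation}

Passing to an extension can only increase $\|M_f\|_{HS}$. Take successive extensions that come within $1/n$ of the largest available value, and let $X_1$ be their inverse limit. In any further extension, $M_f$ is the operator of $X_1$ extended by zero. Let $k_1,\dots,k_r$ be an orthonormal eigenbasis for its eigenvalues $\lambda_i$ with $|\lambda_i|>m/2$, and let $X$ be the factor generated by $\f$. Every extension of $X$ has an ergodic joining with $X_1$ over $X$. So in every extension of $X$ the $k_i$ remain eigenvectors, and $M_f$ has norm at most $m/2$ on their complement.

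Now let a system contain three copies $\f,\f',\f''$ of this process, the last two within a small distance $\e_0$ of $\f$. Let $\Pi$ be the projection to the span of the entries of $\f$. We claim that
\begin{equation}\label{bilip}
\|\f'-\f''\|\ll\|\Pi(\f'-\f'')\| .
\end{equation}
Put $h=f'-f''$. Both $f'$ and $f''$ maximize $u$, so \eqref{hess} is nonnegative at some $g$ between them. Hence $(m-O(\e_0))\|h\|^2\le\frac m2\|h\|^2+O(\|\Pi h\|^2)$. Next, $(M_{f'}-\lambda_i)(k_i'-k_i'')=(M_{f''}-M_{f'})k_i''$, so
\[
\|(M_f-\lambda_i)(k_i'-k_i'')\|\ll\|h\|+\e_0\|k_i'-k_i''\| .
\]
As $M_f-\lambda_i$ is invertible on the complement of $k_1,\dots,k_r$, \eqref{bilip} follows.

\emph{Joinings.} Given a joining as in (1), form its relatively independent square over the first coordinate. In almost every ergodic component, $(\f,\f')$ and $(\f,\f'')$ have the same law. So $\Pi\f'=\Pi\f''$, and $\f'=\f''$ by \eqref{bilip}. Thus the second coordinate is a function of the first, and (1) follows by symmetry.

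\emph{The group.} Since $\f$ generates $X$, the metric $\|z\f-z'\f\|$ defines the topology of $Z$. By \eqref{bilip} and (1), the ball of radius $\e_0$ about $1$ is compact. By the Gleason--Yamabe theorem \cite{Ta} it contains a compact group $H$ which is normal, with Lie quotient, in an open subgroup of $Z$.

Inequality \eqref{bilip} survives if $\Pi$ is replaced by the projection to any finite dimensional space that nearly contains the entries of $\f$. Choosing this space $H$-invariant gives a faithful representation of $H$. So $H$ and $Z$ are Lie groups. Choosing it to consist of smooth vectors shows that $z\mapsto z\f$ is Lipschitz near $1$. Then $\f$ lies in the domain of every generator, so this map is $C^1$. Its derivative is injective because $\f$ generates $X$.
\end{proof}

\section{Derivations}\label{deriv}

We fix $X$ as in Proposition \ref{lie}. The Lie algebra $\z$ of $Z$ acts faithfully on the smooth vectors of $\W\otimes\C$. After dividing by $i$, we regard its elements as symmetric operators. It contains $\R^2$ in its center, with generators $\xi_1=\cos\al$ and $\xi_2=\sin\al$. The angle $\al$ has absolutely continuous spectrum.

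Let $A$ be an abelian subalgebra containing $\R^2$, with basis $a_i$ and centralizer $\cc(A)$. By the spectral theorem, a polynomial $P\in\Sym(A)$ acts as a function of the spectral parameter $\sigma\in A^*$. ``Almost everywhere'' refers to the spectral measure class of $\W$. Let $I(A)$ be the ideal of polynomials that vanish almost everywhere.

A \emph{derivation} is a linear map $Y:A\to\cc(A)$ such that, for every polynomial $P$,
\begin{equation}\label{tangent}
YP:=\sum_i\partial_iP\cdot Ya_i=0\quad\text{on the spectral subspace }\{P=0\}.
\end{equation}
A \emph{biderivation} is a bilinear map $A\times A\to\cc(A)$ that is a derivation in each variable. We put $Y\al=\xi_1Y\xi_2-\xi_2Y\xi_1$. The relation $|\xi|^2=1$ gives $Y(t(\al))=t'(\al)Y\al$ for trigonometric polynomials $t$.

We call $A$ \emph{nondegenerate} if, for every nonzero $k\in A^*\otimes\C$, some $P\in I(A)$ has $\partial_kP\ne0$ almost everywhere, and also $\partial_k^2P=0$ in case $k$ vanishes on $\R^2$. The algebra $\R^2$ is nondegenerate.

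\begin{lemma}\label{nobi}
Some nondegenerate $A$ has no nonzero biderivation.
\end{lemma}

\begin{proof}
Suppose that $A=\R^2+V_0$ is nondegenerate, and that all its biderivations are supported on the spectral subspace $S=\{V_0=0\}$. They then take values in the Lie algebra $\h$ of elements of $\cc(A)$ supported on $S$. This holds initially with $V_0=0$. We shall either finish or decrease $\dim\h$.

A \emph{family of order $s$} is a nonzero trigonometric polynomial $z(\theta)$ with values in $\h\otimes\C$ such that $z^{(j)}(\al)=0$ for $j<s$. Its real or imaginary part is again such a family. If its values span a space of dimension $n$, then $z,\dots,z^{(n-1)}$ is a basis of that space for all but finitely many $\theta$. Hence $s<n$. Let $s$ be the largest order that occurs.

Suppose that a nonzero trigonometric polynomial $z(\theta,\theta')$ vanishes in this sense to order $p$ at $\theta=\al$ and to order $q$ at $\theta'=\al$. Then
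\begin{equation}\label{orders}
p+q\le s .
\end{equation}
Indeed, division by the largest possible power of $e^{i\theta}-e^{i\theta'}$ preserves both conditions, and the restriction to the diagonal is then a family of order $p+q$.

If $s\ge3$, let $V$ be the span of one real family $z$ of order $s$. If $s\le2$, put
\[
W=\{g\in\h:\ g\xi_i\xi_j\in\h\text{ for all }i,j\},\qquad V=\mathrm{span}\{g\xi_i\xi_j:g\in W\}.
\]
Here $V$ is spanned by the families $g\sin^2(\al-\theta)$, which have order $2$. In both cases \eqref{orders}, applied to commutators, shows that $A'=A+V$ is abelian. It is nondegenerate: for $k$ vanishing on $A$, use a relation $z(\al)=0$, which is linear in $V$.

Let $B$ be a biderivation of $A'$. By \eqref{tangent}, a derivation kills $V$ on $\{V=0\}$ and kills $V_0$ on $S$. Moreover $B|_{A\times A}$ is supported on $S$. So $B$ takes values in $\h$ and kills $V_0$.

\emph{The case $s\ge3$.} On the set where $z^{(j)}(\al)=0$, a derivation satisfies
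\begin{equation}\label{jet}
(Yz^{(j)})(\al)+z^{(j+1)}(\al)\,Y\al=0 .
\end{equation}
Thus $B(z(\theta),z(\theta'))$ vanishes to order $s-1$ in each variable. As $2s-2>s$, we get $B(V,V)=0$. At a point of $\{V\ne0\}$, the function $z$ has a zero of finite order at $\al$. There \eqref{jet} shows that $Y|_V=0$ implies $Y\al=0$. Using this in each variable gives $B=0$ on $\{V\ne0\}$. So we may replace $V_0$ by $V_0+V$, and $\h$ becomes smaller.

\emph{The case $s\le2$.} Put $D=B(\al,\cdot)$ and $h=D\al$. With $\xi^\perp=(-\xi_2,\xi_1)$ we have $B(\xi_i,\xi_j)=\xi_i^\perp\xi_j^\perp h$, so $h\in W$. For $g\in W$ put $L_kg=gD\xi_k+\frac12\xi_kDg$. Then
\[
\xi_i(\xi_jL_kg+\xi_kL_jg)=\xi_iD(g\xi_j\xi_k)\in\h .
\]
Taking $j=k$, and then $i=j\ne k$, shows that $L_kg\in W$. Therefore
\[
D\al=h,\qquad Dg=2(\xi_1L_1g+\xi_2L_2g)
\]
defines a polynomial vector field on $S^1\times W^*$. It preserves the ideal of operator relations among $\xi$ and $W$, so its flow preserves the real zero set of that ideal.

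Suppose that $h\ne0$. Choose a point $\sigma$ of this zero set with $h(\sigma)\ne0$, and put $\theta=\al(\sigma)$. The field $Y=\sin(\al-\theta)D$ is complete, since it grows linearly along $W^*$. With $L=\cos\theta\,L_2-\sin\theta\,L_1$ we have
\[
Y\cos(\al-\theta)=-h\sin^2(\al-\theta),\qquad Y\big(g\sin^2(\al-\theta)\big)=2(Lg)\sin^2(\al-\theta).
\]
So along any trajectory of $Y$ in the zero set, $\cos(\al-\theta)$ is an exponential polynomial. It is bounded, and hence almost periodic. Start near $\sigma$ on the $D$-orbit of $\sigma$. This trajectory tends to $\sigma$ in one direction of time, so $\cos(\al-\theta)$ is nonconstant and tends to $1$. This is impossible, so $h=0$.

Now $\xi_i\xi_j\xi_kDg\in\h$. There is no family of order $3$, so $Dg=0$. In the same way $B(\cdot,\al)=0$. Finally $B(g,g')\sin^4(\al-\theta)$ takes values in $\h$, so $B(g,g')=0$. Thus $B=0$.
\end{proof}

\begin{prop}\label{A}
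There is a nondegenerate $A$ with the following properties.
\begin{enumerate}
\item $A$ has no nonzero biderivation, and every derivation maps $A$ to $A$.
\item $\mathrm{ad}\,A$ is nilpotent on $\z$.
\item There is a plane $E\subset A$, with a Euclidean structure, on which every derivation is an infinitesimal rotation. It acts like $\R^2$ on a spectral subspace containing a nonzero part $f_1$ of $f$, and trivially on the complement.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $A$ be as in Lemma \ref{nobi} and let $Y$ be a derivation. The commutator of $Ya$ and $Yb$ is a biderivation, so $A'=A+YA$ is abelian. It is nondegenerate: if $k\ne0$ vanishes on $A$, choose $P\in I(A)$ for the covector $k\circ Y$ and use $YP\in I(A')$.

If a derivation $D$ of $A'$ kills $A$, then applying \eqref{tangent} to the polynomials $YP$ shows that $D\circ Y$ is a derivation of $A$. Hence a biderivation $B$ of $A'$ vanishes successively on $A\times A$, on $A\times YA$ and $YA\times A$, and on $YA\times YA$. We replace $A$ by $A'$ and repeat until the dimension stops growing.

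(2) Otherwise there are nonzero $b\in\z\otimes\C$ and $k\in A^*\otimes\C$ with $ab=b(a+k(a))$ for $a\in A$. Here $k$ vanishes on $\R^2$. The polynomial given by nondegeneracy satisfies $0=Pb=b\,P(\cdot+k)=b\,\partial_kP$. This forces $b=0$.

(3) By Noetherian induction and exhaustion, $A^*$ is, up to a null set, a countable disjoint union of Borel sets $S_j$ such that each polynomial vanishes either almost everywhere or almost nowhere on each $S_j$. Let $I_j$ be the ideal of the former polynomials. For a derivation $Y$, the maps $e^{tY}$ preserve every $I_j$.

Put $\zeta=\xi_1+i\xi_2$. For almost every $\sigma$ we have $(e^{tY}\zeta)(\sigma)\,(e^{tY}\bar\zeta)(\sigma)=1$ for real $t$, and hence for complex $t$. An exponential polynomial without zeros is a single exponential. So $(e^{tY}\zeta)(\sigma)=e^{itw_Y(\sigma)}\zeta(\sigma)$, where $iw_Y(\sigma)$ is an eigenvalue of $Y$. The real polynomial $w_Y=Y\al$ thus takes finitely many values, and every derivation kills it.

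Choose a common level set $S$ of the $w_Y$ with $f_1=1_Sf\ne0$. Applying a suitable polynomial in the derivations to $\zeta$ gives $\zeta_1=1_S\zeta\in A\otimes\C$, and $Y\zeta_1=iw_Y(S)\zeta_1$. Let $E$ have the orthonormal basis $\mathrm{Re}\,\zeta_1,\mathrm{Im}\,\zeta_1$.
\end{proof}

\section{Unique continuation}\label{uc}

Fix $A$ and $E$, and extend the Euclidean structure to $A$. Let $C$ be the centralizer of $A$ in $Z$, with Lie algebra $\cc$. Let $G\subset\mathrm{GL}(A)$ be the group generated by the $e^Y$ for derivations $Y$. We realize $X$ as a compact metric space with a continuous action $x\mapsto y\cdot x$ of the vector group $A$.

Let $Q$ be the product of the unit balls of $E$ and $E^\perp$. Let $L_{R,T}$ multiply $E$ by $R$ and $E^\perp$ by $T$. For $\tau\in[0,1]$, the \emph{rays of type $\tau$} attached to a polynomial $P$, at a zero $\sigma$ of $P$, are the vector $L_{\tau,1}\nabla P(\sigma)\in A$ and, if $P\in\Sym(E)$, also the vector $\nabla P(\sigma)$.

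Let $n_1(\sigma),\dots,n_m(\sigma)$ be the rays attached to fixed generators of $I(A)$ and of $I(A)\cap\Sym(E)$. The second ideal contains the real and imaginary parts of $\zeta_1(|\zeta_1|^2-1)$. So a nonzero covector on $E$ annihilates its gradients only on a null set. By nondegeneracy the same holds for $I(A)$ and covectors on $A$. By compactness, every spectral measure $\rho$ satisfies
\begin{equation}\label{transv}
\sup_{\tau,\,|k|=1}\rho\big\{\sigma:\max_i|k(n_i(\sigma))|\le\delta\big\}\to0\qquad(\delta\to0),
\end{equation}
and the corresponding statement holds for the gradients of each ideal separately.

A \emph{field of type $\tau$} is a measurable family $(J_s)_{s\in A}$ of contractions of $\W$ commuting with $A$, with spectral fibers $J_s(\sigma)$, such that:
\begin{itemize}
\item[(F1)] for each $P$ and almost every zero $\sigma$ of $P$, the function $s\mapsto J_s(\sigma)$ is constant in the direction of the attached rays;
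\item[(F2)] for almost every $s$, if $\|J_s\f-z\f\|\le\e_1$ for some $z\in C$, then $J_s\in C$.
\end{itemize}
The small constant $\e_1$ is fixed in Lemma \ref{limit}. The maps $s\mapsto c\exp(Ys)$, with $c\in C$ and $Y$ a derivation, are fields of type $1$ by \eqref{tangent}. We call them \emph{elementary}. They form a group, which acts on the fields of type $1$ by multiplication.

Let $L_n=L_{R_n,T_n}$ with $R_n\ge T_n\to\infty$. We call a sequence $(x_n,L_n)$ \emph{typical} if
\[
\int\chi(s)\,u(L_ns\cdot x_n)\,ds\to\E u\int\chi
\]
for all rapidly decreasing continuous $\chi$ and all $u$ in a fixed countable subset of $L^1(X)$. This subset contains a dense set of continuous functions $u$, and the functions $|h-u|^4$ for $h$ in a countable dense set of waves. We include in the latter set the entries of $\f$, their derivatives along a basis of $\cc$, the wave $f_1$, and the spectral cutoffs and $A$-derivatives used below. If $\g_n\to1$ in $G$, then $L_n^{-1}\g_nL_n\to1$, because $G$ preserves $E$ and $T_n\le R_n$. So the same limits hold with $\g_nL_n$ in place of $L_n$.

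\begin{lemma}\label{limit}
Let $(x_n,L_n)$ and $(x_n',L_n)$ be typical, with $T_n/R_n\to\tau$, and let $\g_n,\g_n'\to1$ in $G$. Along a subsequence, the image of Lebesgue measure under
\[
s\mapsto(s,\ \g_nL_ns\cdot x_n,\ \g_n'L_ns\cdot x_n')
\]
converges to $ds\,d\nu_s$, where the $\nu_s$ are $A$-invariant self-joinings. The formula $\la J_sh,k\ra=\int h(x')\overline{k(x)}\,d\nu_s$ defines a field of type $\tau$.
\end{lemma}

\begin{proof}
The first assertion follows from typicality and $T_n\to\infty$. We drop the index $n$. For waves $h,k$ with compact $A$-spectrum put $H(y)=h(\g'y\cdot x')$ and $K(y)=k(\g y\cdot x)$.

\emph{Transport.} Let $h,k$ have spectrum in $S_j$ and let $P\in I_j$. Since $G$ preserves $I_j$, the operator $P(-i\partial)$ kills $H$ and $K$. Thus $\int P(-i\partial)[\chi(L^{-1}y)H]\,\bar K\,dy=0$ for test functions $\chi$. Expand by Leibniz's rule and multiply by $T/\det L$. The terms with two or more derivatives on $\chi$ tend to zero, and we obtain
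\[
\sum_i\int\partial_i\chi(s)\,\big\la J_s(L_{\tau,1}\nabla P)_ih,k\big\ra\,ds=0 .
\]
For $P\in\Sym(E)$ we may multiply by $R/\det L$ instead. This proves (F1).

\emph{Absence of oscillation.} We claim that, for almost every $s$, the conditional expectation of $q=h(x')\overline{k(x)}$ on the $A$-invariant sets of $\nu_s$ is the constant $q_0(s)=\la J_sh,k\ra$.

Let $\chi$ be a real Schwartz function with $\hat\chi$ compactly supported, and put $g(s)=\chi(s)^2H(Ls)\overline{K(Ls)}$. Cut $A^*$ into cubes $\Omega$ of side $\delta$. This splits $h$ and $k$, and hence gives $g=\sum g_{\Omega\Omega'}$. Let $\rho$ be the sum of the spectral measures of $h$ and $k$, and put $m_\Omega=\rho(9\Omega)$. Consider the frequencies
\[
\mathcal R=\{\kappa:\ |\kappa|\ge1/\delta,\ |L^{-1}\kappa|\le\delta\}.
\]
If $\kappa\in\mathcal R$ lies in the support of $\hat g_{\Omega\Omega'}$, then $\kappa=L(\sigma-\sigma')+O(1)$, where $\sigma,\sigma'$ are zeros of $I(A)$ within $o(1)$ of $\Omega,\Omega'$. In particular $\Omega'\subset9\Omega$.

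Now expand $P(\sigma')-P(\sigma)=0$ to first order. If $|\kappa_E|\ge1/(2\delta)$, the direction of $\kappa_E$ annihilates, up to $O(\delta)$, the gradients at $\sigma$ of the generators of $I(A)\cap\Sym(E)$. Otherwise $|L^{-1}\kappa|\ge1/(2\delta T)$, and the direction of $L^{-1}\kappa$ does the same for $I(A)$. So the cubes that contribute to a given $\kappa$ have $\sum m_\Omega=o_\delta(1)$, uniformly in $\kappa$. By Cauchy--Schwarz, Plancherel and Lemma \ref{wick},
\[
\limsup_n\int_{\mathcal R}|\hat g|^2\le o_\delta(1)\sum_{\Omega'\subset9\Omega}m_\Omega^{-1}\|h_\Omega\|_4^2\|k_{\Omega'}\|_4^2=o_\delta(1).
\]
On $|\kappa|\le1/\delta$, the function $\hat g$ converges boundedly to the transform of $\chi^2q_0$. Let $\hat\psi$ be a smooth bump supported in the $\delta$-ball, with $|\hat\psi|\le\hat\psi(0)=1$. We conclude that
\[
\int\chi^4\,\|\psi*q\|^2_{L^2(\nu_s)}\,ds\le\int\chi^4|q_0|^2\,ds+o_\delta(1).
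\]
The norm of $\psi*q$ is at least that of the conditional expectation of $q$. This proves the claim. By density, almost every $A$-ergodic component of $\nu_s$ defines the same operator $J_s$.

\emph{Proof of (F2).} Composing with $z^{-1}$, we may assume $z=1$. Let $\lambda$ be an $A$-ergodic component. Then $\int|\f(x)-\f(x')|^2d\lambda\ll\e_1$. By Proposition \ref{lie}, all but a proportion $O(\e_1^{1/2})$ of its $\R^2$-ergodic components are graphs of elements $\exp b$ with $|b|\le\e_1^{1/4}$. The group $A$ permutes these components ergodically, acting on graphs by conjugation.

For $y\in A$, the curve $t\mapsto\mathrm{Ad}(\exp ty)b$ is a polynomial of degree at most $\dim\z$, by Proposition \ref{A}(2). Fix a ball in $\z$ on which $\exp$ is injective. If the polynomial is not constant, it spends only a proportion $O(\e_1^{c})$ of each passage through this ball in $\{|b|\le\e_1^{1/4}\}$. Apply the ergodic theorem to each $y$ in a basis of $A$. For small $\e_1$, a positive proportion of the components is then fixed by $A$. By ergodicity $\lambda$ is the graph of an element of $C$.
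\end{proof}

We write $\|\cdot\|_Q$ for the root mean square over $s\in Q$.

\begin{lemma}[Linearization]\label{linear}
Let $\eta>0$, and let $\e$ be small in terms of $\eta$. If $J$ is a field with $\|J\f-\f\|_Q\le\e$, then $J_s\in C$ for $s\in Q/2$ outside a set of measure $\eta^2\e^2$, and
\[
\|J\f-\f-a\f\|_{Q/2}\le\eta\e
\]
for some $a:Q/2\to\cc$ with $\|a\|_{C^1}\ll\e$. The implied constant does not depend on $\eta$ or $\tau$. For type $1$ we may take $a(s)=a_0+Ys$ with $Y$ a derivation.
\end{lemma}

\begin{proof}
It suffices to treat a subsequence of any sequence of fields with $\e\to0$ and convergent types. Let $\rho$ be the spectral measure of $\f$. Put $u=J\f-\f$ and $w(s,\sigma)=|u(s,\sigma)|^2/|\f(\sigma)|^2\le4$.

Let $\mu_\sigma$ be the law of $\sum t_in_i(\sigma)/(1+|n_i(\sigma)|)$, with the $t_i$ independent and uniform in a fixed small interval about $0$. By (F1), $u(\cdot,\sigma)$ and $w(\cdot,\sigma)$ are invariant under convolution with $\mu_\sigma$. By \eqref{transv},
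\[
\omega(\kappa)=\int|\hat\mu_\sigma(\kappa)|^2d\rho(\sigma)\to0\qquad(\kappa\to\infty),
\]
uniformly in the type. For fixed $\lambda>0$ let $S=\{s\in\frac34Q:\|u(s)\|>\lambda\}$, so that $|S|\to0$. Then
\[
\lambda^2|S|\le\iint_Qw\cdot(\mu_\sigma*1_S)\,ds\,d\rho
\ll\e\Big(\int\omega\,|\hat1_S|^2\Big)^{1/2}=o(\e|S|^{1/2}).
\]
So $|S|=o(\e^2)$. This remains true if $\lambda\to0$ slowly enough.

On $\frac34Q\setminus S$, (F2) gives $J_s=\exp b(s)$ with $b(s)\in\cc$ and $|b(s)|\asymp\|u(s)\|$. Put $b=0$ on $S$. Then $Jh-h=bh+o(\e)$ in $L^2(\frac34Q)$, both for $h=\f$ and for every smooth wave $h$.

For a fixed tuple $\mathbf k$, the function $\la u(s),\mathbf k\ra$ on $\frac34Q$ is unchanged if $u(\cdot,\sigma)$ is replaced by $\mu_\sigma*(1_Qu(\cdot,\sigma))$. By Cauchy--Schwarz in $\sigma$ and \eqref{transv}, the resulting Fourier transforms, divided by $\e$, have uniformly small $L^2$ tails. So $\la u,\mathbf k\ra/\e$ is precompact in $L^2(\frac34Q)$. Taking $\mathbf k\in\cc\f$, we find that $b/\e$ converges along a subsequence to some $b_0$ of norm $O(1)$.

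Passing to the limit in (F1), we see that $\sum_jn(\sigma)_j\,\partial_jb_0(s)$ vanishes as an operator for every ray $n$ of the limiting type. For $n_1,\dots,n_m$ this is a first order system in $s$ with constant coefficients. Its symbol is injective by \eqref{transv} and faithfulness, uniformly in $\tau\in[0,1]$. Interior elliptic estimates give $\|b_0\|_{C^1(Q/2)}\ll1$. For type $1$, the gradient of $b_0$ is a derivation at each point. Its Hessian is then a biderivation, and so vanishes. Take $a=\e b_0$.
\end{proof}

\begin{prop}[Unique continuation]\label{cont}
If $\e$ is small, a field of type $1$ with $\|J\f-\f\|_Q\le\e$ equals $\exp(a_0+Ys)$ for almost every $s\in A$. Here $a_0\in\cc$, $Y$ is a derivation, and $|a_0|+|Y|\ll\e$.
\end{prop}

\begin{proof}
By Lemma \ref{linear}, division by an elementary field of size $O(\e)$ reduces the mean distance to $\e/8$ on $Q/2$. We iterate this about any $s_0\in Q/2$. The corrections are summable. They give an elementary field $z_{s_0}$ of size $O(\e)$ with
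\[
\|J\f-z_{s_0}\f\|_{s_0+rQ}\ll\e r^3\qquad(r\le1/2).
\]
For two centers at distance $r$, the parameters $(a_0,Y)$ of these fields differ by $O(r^2)$. So they do not depend on $s_0$. By Lebesgue differentiation and (F2), $J$ is elementary on $Q/2$.

Divide by this elementary field. Suppose there is a largest ball about $0$ on which $J=1$, and let $s_0$ be on its boundary. For almost every $\sigma$, some $n_i(\sigma)$ is transverse to the boundary at $s_0$. So for $s$ close to $s_0$, one of the lines $s+\R n_i(\sigma)$ enters the ball, except for a set of $\sigma$ of arbitrarily small $\rho$-measure. By (F1), $\|J_s\f-\f\|$ is uniformly small near $s_0$. By the first paragraph $J$ is elementary near $s_0$, and hence equals $1$ there. As the boundary is compact, this contradicts maximality.
\end{proof}

\section{Proof of Theorem \ref{gauss}}\label{count}

Suppose the theorem is false, and keep the notation above. For $p=(x,\g)$ and $p'=(x',\g')$ in $X\times G$, define
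\[
d_{R,T}(p,p')=\big\|\f(\g L_{R,T}s\cdot x)-\f(\g'L_{R,T}s\cdot x')\big\|_Q .
\]
We choose, in this order, a large $K$, a small $\e$, a large $R_0$ and a large $j$. We first let $(R,T)$ grow from $(R_0,R_0)$ by $j$ steps $(R,R)\to(KR,KR)$. We then take $j$ steps $(R,T)\to(R/2,T/K)$, ending at $(R_1,R_0)$ with $R_1=(K/2)^jR_0$.

The boxes $L_{R,T}Q$ form two nested chains. Ergodic averages over a nested family of symmetric convex sets satisfy a weak $(1,1)$ maximal inequality whose constant depends only on the dimension \cite{Te}. Constants and bounded coboundaries span a dense subspace of $L^1$. So there are sets of \emph{good} points, depending on $R_0$ and $j$ and of measure at least $3/4$, such that any sequence of good points and boxes from these chains is typical as $R_0\to\infty$.

Below, $x$ is good and $|\g-1|\ll1/R_0$. We claim that there is a number $N$, independent of $K$ and $\e$, for which the following hold once $R_0$ is large, uniformly in $j$.

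\begin{itemize}
\item[(a)] A set of $d_{R,R}$-diameter at most $\e$ splits into $N$ sets of $d_{KR,KR}$-diameter at most $\e$, after each $\g$ is changed by $O(1/R)$ within $G$.
\item[(b)] A set of $d_{R,T}$-diameter at most $\e$ splits into $N$ sets of $d_{R/2,T/K}$-diameter at most $\e$.
\end{itemize}

Fix one element $(x_0,\g_0)$ of the set, and compare any other element $(x,\g)$ with it. By Lemma \ref{limit}, every sequence of such pairs with $R_0\to\infty$ has a limit field with $\|J\f-\f\|_Q\le\e$. The approximations below therefore hold uniformly for large $R_0$.

In case (a), the limit is $\exp(a_0+Ys)$ on all of $A$, by Proposition \ref{cont}. Replacing $\g$ by $\g e^{-Y/R}$ turns it into the constant $\exp a_0$. The tuples $(\exp a_0)\f$ with $|a_0|\ll\e$ have an $\e/4$-net of bounded cardinality, which we take from our countable set. So $\f(\g y\cdot x)$ is within $\e/2$ of $\mathbf h(\g_0y\cdot x_0)$ in root mean square on $L_{KR,KR}Q$, for some $\mathbf h$ in the net. We sort the elements by $\mathbf h$.

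In case (b), Lemma \ref{linear} gives
\[
\f(\g Ls\cdot x)=(\f+a(s)\f)(\g_0Ls\cdot x_0)+O(\eta\e),\qquad L=L_{R,T},
\]
in root mean square on $Q/2$. On the smaller box $L_{1/2,1/K}Q$ the error is $O_K(\eta\e)$, which is below $\e/4$ if $\e$ is small in terms of $K$. By Arzel\`a--Ascoli, the functions $a\f$ with $\|a\|_{C^1}\ll\e$ have a uniform $\e/8$-net whose cardinality does not depend on $K$ or $\e$. We sort by the nearest member. This proves the claim.

By separability, a set of good points of measure at least $1/2$ splits into $N_0=N_0(R_0,\e)$ parts of $d_{R_0,R_0}$-diameter at most $\e$, with $\g=1$. Apply (a) $j$ times and then (b) $j$ times. The changes of $\g$ add up to $O(1/R_0)$, as required. We obtain $N_0N^{2j}$ parts of $d_{R_1,R_0}$-diameter at most $\e$.

Each $\g$ acts on $E$ by a rotation, and $|\g y-y|\ll1$ for $|y|\le R_0$. So we can split each part into $O_\e(R_1)$ pieces, on each of which $\g y$ varies by an arbitrarily small fixed amount, uniformly for $y\in L_{R_1,R_0}Q$. By typicality we may replace all the $\g$ in one piece by a single element, at a cost of $\e$. A change of variables then removes this element.

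The wave $f_1$ is the convolution of $f$ with a compactly supported function on $E$, since the $E$-spectrum lies in the origin and the unit circle. So for $x,x'$ in one piece, $f_1(y\cdot x)$ and $f_1(y\cdot x')$ are within $O(\e)$ in root mean square on $B=\frac14L_{R_1,R_0}Q$. Each has root mean square close to $\|f_1\|$. Therefore
\[
q(x,x'):=\frac1{|B|}\int_Bf_1(y\cdot x)f_1(y\cdot x')\,dy\ge\tfrac12\|f_1\|^2 .
\]
We may enlarge the pieces to measurable balls of radius $O(\e)$ within the good set. By Cauchy--Schwarz, the last inequality holds for independent random $x,x'$ with probability $\gg(N_0N^{2j}R_1)^{-1}$.

On the other hand, let $c$ be the covariance of $f_1$ along $E$, and let the $v_i$ range over the disc of radius $R_1/4$ in $E$. By Jensen's inequality in $E^\perp$, Lemma \ref{wick} and \eqref{decay},
\[
\E q^4\le\operatorname*{avg}_{v_1,\dots,v_4}\Big(\E\prod_if_1(v_i\cdot x)\Big)^2
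\le9\Big(\operatorname*{avg}_{v_1,v_2}c(v_1-v_2)^2\Big)^2\ll R_1^{-2}.
\]
Hence $N_0N^{2j}\gg R_1\ge(K/2)^j$, with a constant independent of $j$. For $K>2N^2$ and $j\to\infty$ this is a contradiction. \qed

\section{Proof of Theorems \ref{main} and \ref{uniform} and Corollary \ref{mean}}

Let $\B_l'=\{\vp\in\B_l:\En(\vp)\le l^{-1/300}\}$. Its complement has size $O(l^{49/50})$ by \eqref{avg}. Under Lindel\"of the complement is empty for large $l$, by Lemma \ref{GLH}. Both theorems thus follow from the next Proposition, and Corollary \ref{mean} then follows from Courant's bound.

\begin{prop}
Any sequence of real unit vectors $\vp\in\H_l$ with $l\to\infty$ and $\En(\vp)\to0$ satisfies the three conclusions of Theorem \ref{main}.
\end{prop}

\begin{proof}
Let $F$ be a limit of $F_\vp$. By Proposition \ref{cov}, Theorem \ref{gauss} applies in almost every ergodic component to all finite sums $\sum c_iF(v_i)$. So almost every component is Berry's wave. This proves (3).

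The event that $F(0)>0$ and $F<0$ on $\{|v|=3\}$ is open. It has positive probability, because $J_0(|v|)$ lies in the support of $F$ and $J_0(3)<0$. So a positive proportion of the sphere is covered by nodal domains lying in discs of radius $3/l$. This proves (2).

For (1), let $D_x$ be the nodal domain containing $x$. Then
\[
\frac{\N(\vp)}{4\pi l^2}=\E_x\frac1{l^2\,\mathrm{area}(D_x)} .
\]
The integrand is bounded, by the Faber--Krahn inequality. Almost surely, Berry's wave has no singular zero and does not vanish at $0$, so its bounded nodal domains are stable under small $C^1$ perturbations. Let $D_0$ be its nodal domain at $0$. For all but countably many $R$, the contribution of the $x$ with $D_x\subset B(x,R/l)$ therefore tends to $\E[1_{D_0\subset B(0,R)}/\mathrm{area}(D_0)]$.

The other $x$ lie in domains of diameter at least $R/l$. Every disc of radius $C/l$ meets the nodal set. Every boundary component of a nodal domain contains a closed nodal curve, and so has diameter $\gg1/l$ by Faber--Krahn. A domain of diameter at least $R/l$ contains the centers of $\gg R$ disjoint discs of radius $2C/l$, so its boundary has length $\gg R/l$. The whole nodal set has length $O(l)$, by Crofton's formula and B\'ezout's theorem. Hence there are $O(l^2/R)$ such domains.

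Letting $R\to\infty$ gives
\[
\N(\vp)/l^2\to4\pi\,\E\big[1_{D_0\text{ bounded}}/\mathrm{area}(D_0)\big].
\]
The same argument applies to the expected nodal count of a random spherical harmonic, whose local limit is also Berry's wave. So this constant is $c_{NS}$.
\end{proof}

\section{Notation}

\begin{center}
\begin{tabular}{ll}
$\B_l$ & Orthonormal basis of Hecke eigenfunctions of degree $l$.\\
$F_\vp$ & The function $\vp$ rescaled about a random frame.\\
$U_\vp$, $\En(\vp)$ & Density of $\vp$ on great circles, and its deviation from $1$.\\
$\W$ & The real waves of a system.\\
$X$, $\f$, $Z$ & The rigid system, its generators and its centralizer.\\
$A$, $E$, $f_1$ & The algebra, plane and wave of Proposition \ref{A}.\\
$C$, $G$ & Centralizer of $A$, and the group generated by its derivations.
\end{tabular}
\end{center}

Unmarked norms are $L^2$ norms. From Section \ref{rigid} to Section \ref{count}, implied constants may depend on $X$.

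\end{document}
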